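\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{lem}{Lemma}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\Hyp}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\mcH}{\mathcal H}
\newcommand{\mcL}{\mathcal L}
\newcommand{\mcR}{\mathcal R}
\newcommand{\mcT}{\mathcal T}
\newcommand{\mcW}{\mathcal W}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\fp}{\operatorname{f.p.}}

\begin{document}

\title[Growth of torsion on branched coverings]
{Exponential growth of torsion on branched coverings of hyperbolic manifolds}
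\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a closed hyperbolic manifold of odd dimension and $B$ a totally
geodesic submanifold of codimension two. For large $m$, the flat bundle of
highest weight $(m,\dots,m)$ is acyclic, with a uniform spectral gap, on all
coverings of $M$ branched along $B$ with bounded ramification. We compute its
analytic torsion to leading order; the branch locus contributes a term of its
own. If $M$ is standard arithmetic, the twisted integral homology of every such
covering is therefore exponentially large in the degree. This extends the
theorem of Bergeron and Venkatesh to the odd-dimensional Gromov--Thurston
manifolds, which are negatively curved but not locally symmetric.
\end{abstract}

\maketitle

\section{Introduction}

Finite coverings of a closed negatively curved manifold of odd dimension are
expected to have a large amount of torsion in their homology. Conjectures
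of W.~L\"uck (\cite[Conjecture~11.3]{Lu1} together with \cite{Lu2}) predict
that it grows exponentially with the degree along exhausting towers. The main
positive result concerns twisted coefficients and locally symmetric spaces.

Throughout, $n=2l+1\ge3$ and $M=\Gamma\backslash\Hyp^n$ is a closed oriented
hyperbolic manifold. We call $M$ \emph{standard arithmetic} if
$\Gamma\subset\SO(q,\mathcal O_\K)$, where $q$ is a quadratic form over a
totally real number field $\K$, of signature $(n,1)$ at one place and definite
at the others. The following is a case of the theorem of N.~Bergeron and
A.~Venkatesh \cite[Theorem~1.4 and Section~8]{BV}.

\begin{theo}[Bergeron--Venkatesh]\label{thmA}
If $M$ is standard arithmetic, it carries a local system $L$ of free abelian
groups of finite rank such that
\[
 \liminf_{i\to\infty}\frac1{\vol M_i}
 \sum_{j\equiv l\ (2)}\log|H_j(M_i;L)_{\mathrm{tors}}|>0
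\]
for every tower of congruence coverings $M_i$ whose injectivity radius tends
to infinity.
\end{theo}

The proof uses harmonic analysis on the isometry group twice: to find a flat
bundle whose Laplacians have a spectral gap uniform over all coverings, and to
show that its $L^2$-torsion is not zero. This leaves the question whether the
phenomenon persists for negatively curved manifolds which are not homotopy
equivalent to locally symmetric ones.

The basic examples of such manifolds are those of M.~Gromov and
W.~Thurston~\cite{GT}. Let $B\subset M$ be a closed, embedded, oriented,
totally geodesic submanifold of codimension two, not necessarily connected. A
\emph{branched covering} $p\colon M'\to M$ will always mean the completion of a
finite covering of $M\setminus B$. Each component $B'$ of $p^{-1}(B)$ has a
ramification index $e(B')\ge1$. When $B$ is null-homologous there are cyclic
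branched coverings of every degree. Starting from standard arithmetic
manifolds, Gromov and Thurston obtained in this way, in all dimensions at least
four, negatively curved manifolds which are not homotopy equivalent to
hyperbolic ones. We answer the question for all of them in odd dimensions.

\begin{theo}\label{thmB}
Let $M$ be standard arithmetic, $B\subset M$ as above, and $k\ge1$. There is
$c>0$ and, for every large integer $m$, a non-zero local system $L_m$ of free
abelian groups of finite rank on $M$ with the following property. For every
branched covering $p\colon M'\to M$ with ramification indices at most $k$, the
groups $H_j(M';p^*L_m)$ are finite and
\[
 \sum_j(-1)^{j+l}\log|H_j(M';p^*L_m)|\ \ge\ c\,m\,\rk(L_m)\,\deg p .
\]
\end{theo}

A finite covering of $M'$ is again a branched covering of $M$, with the same
bound $k$. So the torsion grows exponentially along \emph{every} sequence of
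finite coverings of a Gromov--Thurston manifold of odd dimension. This includes
the exhausting towers, which exist by the work of A.~Giralt~\cite{Gi} and are
not pulled back from $M$. No hypothesis is made on the injectivity radius or on
the size of a tube around $B$.

Theorem~\ref{thmB} comes from two analytic results, which need no
arithmeticity. For an integer $m\ge1$, let $V_m$ be either of the two
irreducible complex representations of $\SO_0(n,1)$ with highest weight
$(m,\dots,m,\pm m)$, and let $E_m\to M$ be the associated flat bundle. Fix
$R\in\,]0,1]$ not larger than the normal injectivity radius of $B$. The
hyperbolic metric lifts to a metric on $M'$ with cone angle $2\pi e(B')$ along
$B'$.

\begin{theo}\label{thmC}
There is a constant $C_n$, depending only on $n$, with the following property.
Let $p\colon M'\to M$ be a branched covering with ramification indices at most
$k$, and let $F$ be a unitary flat bundle on $M'$. If $m\ge C_nk^2R^{-3}$, then
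\[
 H^*(M';p^*E_m\otimes F)=0,
\]
and the spectrum of the Hodge Laplacian of the cone metric with these
coefficients is bounded below by $(C_nk^2m)^{-2}$ in all degrees.
\end{theo}

Let $T$ denote the Ray--Singer analytic torsion. Let $\tau_n(V_m)$ be the
$L^2$-torsion per unit volume of $\Hyp^n$ with coefficients in $V_m$, and let
$\tau_{n-2}(V_m)$ be that of $\Hyp^{n-2}$ with coefficients in the restriction
of $V_m$. The definitions are recalled in Section~\ref{sec:torsion}.

\begin{theo}\label{thmD}
Fix $M$, $B$ and $k$. As $m\to\infty$,
\begin{multline*}
 \frac{\log T(M';p^*E_m\otimes F)}{\rk F}
 =\vol(M')\,\tau_n(V_m)
  -\sum_{B'}\bigl(e(B')-1\bigr)\vol(B')\,\tau_{n-2}(V_m)\\
  +O\bigl(\deg p\cdot\sqrt m\,\log m\cdot\dim V_m\bigr),
\end{multline*}
uniformly in all branched coverings $p$ with ramification indices at most $k$
and in all unitary flat bundles $F$ on $M'$.
\end{theo}

The first term has size $\deg p\cdot m\dim V_m$, and the second has the same
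sign as the first. Hence they cannot cancel.

\subsection*{Remarks}
For $B=\emptyset$, Theorem~\ref{thmC} follows from the formula of Matsushima
and Murakami~\cite{MM}; see also \cite{BW,BV}. In that case
Theorem~\ref{thmD} is due to W.~M\"uller~\cite{Mu2} and to M\"uller and
J.~Pfaff~\cite{MP}, with a better error term. Its application to homology as
$m\to\infty$ is in \cite{MaM,MP2}. Theorem~\ref{thmA} was extended to
Benjamini--Schramm convergent sequences of locally symmetric spaces in
\cite{ABB}.

J.-M.~Bismut, X.~Ma and W.~Zhang~\cite{BMZ} treat sequences of flat bundles on
general manifolds under a pointwise non-degeneracy condition. For the pulled
back Hermitian metric that condition fails along the ramification locus, and
the second term of Theorem~\ref{thmD} is produced there.

Cone angles larger than $2\pi$ are a real obstacle to vanishing theorems. In
dimension three, and for the adjoint representation, the Bochner method gives
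infinitesimal rigidity for angles at most $2\pi$ (Hodgson and
Kerckhoff~\cite{HK}), and rigidity can fail for larger angles
(Izmestiev~\cite{Iz}). We make no integration by parts at the cone. We use
instead the homotopy behind Wigner's lemma in Lie algebra cohomology
\cite[Chapter~I]{BW}, applied to the symmetry group of a tube around $B$. The
weight $(m,\dots,m,\pm m)$ is chosen because a suitable quadratic element of
the enveloping algebra of this smaller group is a scalar on $V_m$.

Outside the locally symmetric setting, G.~Avramidi, B.~Okun and K.~Schreve
obtained exponential torsion growth for certain right-angled Artin groups from
the growth of homology modulo a prime~\cite{AOS1}. They also studied the
$L^2$-Betti numbers of Gromov--Thurston manifolds~\cite{AOS2}. We know of no
earlier proof of exponential torsion growth along all exhausting towers, with
any coefficients, for a closed Riemannian manifold of negative curvature which
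is not homotopy equivalent to a locally symmetric space. As in~\cite{BV}, the
coefficients must be twisted and only the parity of the degree carrying the
torsion is determined. We prove nothing about trivial coefficients.

Section~\ref{sec:geo} fixes the setting and collects the properties of $V_m$.
Section~\ref{sec:tube} constructs the homotopy on a tube, and
Section~\ref{sec:gap} deduces Theorem~\ref{thmC}. In Section~\ref{sec:heat} we
introduce smooth metrics depending on $m$ and estimate their heat kernels.
Theorem~\ref{thmD} is proved in Section~\ref{sec:torsion} and
Theorem~\ref{thmB} in Section~\ref{sec:hom}.

\section{The geometric setting}\label{sec:geo}

\subsection{The representations}
Let $G=\SO_0(n,1)$ act on $\R^{n,1}$, with orthonormal basis $v_0,\dots,v_n$
and $v_0$ timelike. Denote by $P_j$ the infinitesimal boost in the plane
$(v_0,v_j)$ and by $K_{ij}$ the infinitesimal rotation in the plane
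$(v_i,v_j)$, for $1\le i,j\le n$. The $P_j$ form an orthonormal basis of the
tangent space of $\Hyp^n$ at $o=v_0$. Let $G_0=\SO_0(n-2,1)$ be the subgroup
fixing $v_{n-1}$ and $v_n$, let $K_0=\SO(n-2)\subset G_0$, and put
$J=K_{n-1,n}$. The Casimir elements of $G$ and $G_0$ are
\[
 \Omega=\sum_{j\le n}P_j^2-\sum_{i<j\le n}K_{ij}^2,\qquad
 \Omega_0=\sum_{j\le n-2}P_j^2-\sum_{i<j\le n-2}K_{ij}^2 .
\]

Write $\rho$ for the representation on $V=V_m$. We fix an \emph{admissible}
scalar product: the $\rho(P_j)$ are Hermitian and the $\rho(K_{ij})$ are
skew-Hermitian. The coordinates of all weights lie in $[-m,m]$, so these
operators have norm at most $m$. The bundle $E_m$ is the quotient of
$\Hyp^n\times V$, with the metric $|v|_{g\cdot o}=|\rho(g)^{-1}v|$.

In Sections~\ref{sec:geo}--\ref{sec:gap}, the letter $C$ denotes constants
depending only on $n$.

\begin{lem}\label{lem:alg}
Put $c_m=(l-1)m(m+l)$ and $W_0=\sum_{j\le n-2}\rho(P_j)^2$. Then:
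\begin{enumerate}
\item $\sum_{j\le n}\rho(P_j)^2=m(m+l)$;
\item $\rho(\Omega_0+J^2)=c_m$;
\item every irreducible $K_0$-module occurring in $V$ occurs in
 $V^0=\ker\rho(J)$;
\item $\tr\exp(-W_0/m)\le C\,m^{-(n-2)/2}\dim V$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $\rho(\Omega)=\sum_{i=0}^lm(m+2i)=(l+1)m(m+l)$. For $0\le a\le n$, let
$N_a$ be the sum of the terms of $\Omega$ whose plane contains $v_a$. Then
$\Omega-N_a$ is the Casimir element of the stabiliser of $v_a$, whose
complexified Lie algebra is $\mathfrak{so}(2l+1)$. By the interlacing rule, $V$
stays irreducible under this algebra, with highest weight $(m,\dots,m)$ and
Casimir eigenvalue $lm(m+l)$. Hence
\[
 \rho(N_a)=m(m+l)\qquad\text{for all }a .
\]
For $a=0$ this is (1). Assertion (2) follows from
$\Omega=\Omega_0+N_{n-1}+N_n+J^2$.

The subgroup $\SO_0(2,1)$ generated by $P_{n-1},P_n,J$ commutes with $K_0$, so
it acts on the multiplicity space of each $K_0$-type. A non-zero
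finite-dimensional representation of $\SO_0(2,1)$ has a non-zero vector
annihilated by $J$. This gives (3).

If $l=1$, the eigenvalues of $W_0$ are the numbers $\kappa^2$ with
$\kappa=-m,\dots,m$, and (4) is clear. Let $l\ge2$. Two more applications of the
interlacing rule show that the $K_0$-types of $V$ are the modules $U_j$ of
highest weight $(m,\dots,m,j)$, $0\le j\le m$, with multiplicity $2j+1$. The
Casimir element $\Omega_{K_0}=-\sum_{a<b\le n-2}K_{ab}^2$ acts on $U_j$ by
$(l-2)m(m+l)+j(j+1)$. With $\Omega'=P_{n-1}^2+P_n^2-J^2$ we have
\[
 \Omega=\Omega_{K_0}+N_0+N_{n-1}+N_n-\Omega' .
\]
So $\Omega'$ acts by $j(j+1)$ on the multiplicity space of $U_j$, which is
therefore the module of spin $j$. On its line where $J=i\kappa$,
$|\kappa|\le j$, assertion (1) gives
\[
 W_0=m(m+l)-j(j+1)+\kappa^2\ \ge\ m(m-j)+\kappa^2 .
\]
By Weyl's dimension formula,
\[
 \dim U_j\le C\,m^{l(l-1)/2}(1+m-j)^{l-2},\qquad
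 \dim V\ge C^{-1}m^{l(l+1)/2}.
\]
Summing over $j$ and $\kappa$ we get
$\tr\exp(-W_0/m)\le Cm^{1/2-l}\dim V$, which is (4).
\end{proof}

\subsection{A Weitzenb\"ock formula}
Let $X$ be a Riemannian manifold of dimension at most $n$, let $\varphi$ be a
smooth map from $X$ to an oriented hyperbolic $n$-manifold, and let $F$ be a
unitary flat bundle on $X$. Neither manifold needs to be complete. Give
$\varphi^*E_m\otimes F$ the induced metric. Its flat connection is $\nabla+A$,
where $\nabla$ is unitary and $A(Y)=\rho(d\varphi\,Y)$ is Hermitian. Here
tangent vectors of $\Hyp^n$ are identified with boosts. For an orthonormal
frame $(Y_i)$ put $A_i=A(Y_i)$ and
\[
 W=\sum_iA_i^2\ge0 .
\]
The next formula is classical; see \cite{MM,BMZ}.

\begin{lem}\label{lem:weitz}
The Hodge Laplacian with coefficients in $\varphi^*E_m\otimes F$ satisfies
\[
 \Delta=\nabla^*\nabla+W+\mathcal E,\qquad
 |\mathcal E|\le C\bigl(|\mathrm{Riem}_X|+m|d\varphi|^2+m|\nabla d\varphi|\bigr).
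\]
In particular, let $\varphi$ be a local isometry and let $m$ exceed a constant
depending only on $n$. Then every compactly supported form $u$ of class $H^1$
satisfies, with $D=d+d^*$,
\begin{equation}\label{eq:MM}
 \|Du\|\ge\frac m2\,\|u\| .
\end{equation}
\end{lem}

\begin{proof}
Let $\epsilon_i$ and $\iota_i$ be exterior and interior multiplication by
$Y_i$. Then $d=\sum\epsilon_i(\nabla_i+A_i)$ and
$d^*=\sum\iota_i(-\nabla_i+A_i)$. At the centre of a synchronous frame,
\[
 \Delta=\sum_i(-\nabla_i+A_i)(\nabla_i+A_i)
 +\sum_{i,j}\epsilon_i\iota_j\,[\nabla_i+A_i,-\nabla_j+A_j].
\]
The curvature of $\nabla$ on the coefficient bundle is $-[A_i,A_j]$. So
$\mathcal E$ is linear in $\mathrm{Riem}_X$, $\nabla A$ and the $[A_i,A_j]$. The
form $A$ of the target is parallel, whence
$|\nabla A|\le Cm|\nabla d\varphi|$. Since $\rho$ is a representation,
$|[A_i,A_j]|\le Cm|d\varphi|^2$. For a local isometry $W=m(m+l)$ by
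Lemma~\ref{lem:alg}(1), so that $\Delta\ge m^2-Cm$.
\end{proof}

\subsection{Branched coverings}\label{sec:cone}
The open tube of radius $R$ around $\Hyp^{n-2}\subset\Hyp^n$ has an $e$-fold
branched covering $\mcT_e$, with metric
\[
 dr^2+\sinh^2\!r\,d\theta^2+\cosh^2\!r\;g_{\Hyp^{n-2}},\qquad
 0\le r<R,\quad\theta\in\R/2\pi e\Z .
\]
The group $H_e=G_0\times\R/2\pi e\Z$ acts on $\mcT_e$ by isometries, the circle
being generated by $J$. It acts on $V$ through the natural homomorphism
$H_e\to G$.

Let $p\colon M'\to M$ be a branched covering. We write $r$ for the distance to
$p^{-1}(B)$. Since $M$ and $B$ are oriented, the tube $\{r<R\}$ around a
component $B'$ of index $e$ is a quotient $\Lambda\backslash\mcT_e$. Here
$\Lambda\cong\pi_1(B')$ is a cocompact lattice in $H_e$ acting freely on
$\Hyp^{n-2}$. We make $M'$ a smooth manifold by taking $(r,\theta/e)$ as polar
coordinates on the normal discs. The cone metric is then bounded above and
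below by multiples of a smooth metric.

Consider $L^2$-forms on $M'\setminus p^{-1}(B)$ with values in
$p^*E_m\otimes F$, and give $d$ its maximal domain. There are cut-off functions
vanishing near $p^{-1}(B)$ which tend to $1$ almost everywhere and whose
differentials tend to $0$ in $L^2$. Multiplying test forms by them, we see that
$d$ is also the distributional differential on $M'$. So this Hilbert complex
computes $H^*(M';p^*E_m\otimes F)$.

Let $d^*$ be the Hilbert space adjoint and $D=d+d^*$. The Hodge Laplacian in
Theorem~\ref{thmC} is $D^2$. Multiplication by a Lipschitz function $\psi$
preserves $\dom D$, and $|[D,\psi]u|=|d\psi||u|$. We also recall a consequence
of the Hodge decomposition (compare \cite{Do}): for $a>0$,
\begin{equation}\label{eq:prim}
 \begin{gathered}
 \|u\|\le a\|Du\|\ \text{ on }\dom D\quad\text{if and only if}\\
 \text{every closed $u$ has a primitive of norm at most }a\|u\| .
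 \end{gathered}
\end{equation}

\section{Description of the de Rham complex on a tube}\label{sec:tube}

We fix one tube $\Lambda\backslash\mcT_e$, with $e\le k$. As $\mcT_e$ is
contractible, $F$ is given there by a unitary representation $\chi$ of
$\Lambda$.

\subsection{A homotopy formula}
The group $H_e$ acts on $V$-valued forms on $\mcT_e$ by
$a\cdot u=\rho(a)(a^{-1})^*u$. This action preserves the pointwise norm and
commutes with $d$. Forms on the quotient tube are the
$V\otimes\C^{\rk F}$-valued forms with $\gamma\cdot u=\chi(\gamma)^{-1}u$ for
$\gamma\in\Lambda$.

An element $\xi$ of the Lie algebra of $H_e$ defines a Killing field, with
contraction $\iota_\xi$. By Cartan's formula, it acts on smooth forms on
$\{r>0\}$ by
\[
 \lambda(\xi)=\rho(\xi)-(d\iota_\xi+\iota_\xi d).
\]
Here $\rho(\xi)$ is a constant matrix, so $d$, $\rho(\xi)$ and $\lambda(\xi)$
commute with one another. Therefore
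\[
 \rho(\xi)^2-\lambda(\xi)^2=dh_\xi+h_\xi d,\qquad
 h_\xi=\iota_\xi\bigl(\rho(\xi)+\lambda(\xi)\bigr).
\]
Put
\[
 h=h_J+\sum_{j\le n-2}h_{P_j}-\sum_{i<j\le n-2}h_{K_{ij}},\qquad
 Q=c_m-\lambda(\Omega_0+J^2).
\]
Lemma~\ref{lem:alg}(2) now gives
\begin{equation}\label{eq:hom}
 dh+hd=Q .
\end{equation}
The symmetric tensor defining $\Omega_0+J^2$ is invariant under $\Ad(H_e)$.
Hence $h$ and $Q$ commute with $H_e$, and they descend to
$\Lambda\backslash\mcT_e$.

\subsection{Separation of variables}
Let $x_r$ be the point with angle $\theta=0$ above $\exp(rP_n)\cdot o$. Its
orbit under $H_e$ is the level set of $r$, and its stabiliser is $K_0$. The
element $\exp(rP_n)$ commutes with $K_0$. It identifies the fibre
$\bigwedge T^*_{x_r}\otimes V$, isometrically and equivariantly, with the
$K_0$-module
\[
 \mcW=\textstyle\bigwedge\R^n\otimes V
     =\bigwedge\R^2\otimes\bigwedge\R^{n-2}\otimes V ,
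\]
where $K_0$ acts trivially on $\R^2$.

Let $\mcL=L^2(\Lambda\backslash H_e;\chi)$, with the unitary action $\mcR$ of
$H_e$ by right translation. To a form $u$ we associate
$f(r)(a)=(a^{-1}\cdot u)(x_r)$. This identifies $L^2$-forms on the tube with
\[
 L^2\bigl(\,]0,R[,\ \sinh r\cosh^{n-2}\!r\,dr;\ \mcH\bigr),\qquad
 \mcH=(\mcL\otimes\mcW)^{K_0}.
\]
The space $\mcH$ consists of the $L^2$-sections of a vector bundle over the
closed manifold $\Lambda\backslash H_e/K_0$. The Killing fields $K_{ij}$,
$i,j\le n-2$, vanish at $x_r$. So our two operators become
\begin{align}
 Q&=c_m-\mcR(\Omega_0)-\mcR(J)^2,\label{eq:Q}\\
 h&=\sum_{\xi\in\{P_1,\dots,P_{n-2},J\}}
   \iota_{\xi(x_r)}\Bigl(\rho\bigl(\Ad(\exp(-rP_n))\xi\bigr)-\mcR(\xi)\Bigr).
   \label{eq:h}
\end{align}
Neither differentiates in $r$. The operator $Q$ is independent of $r$, and it
is elliptic and self-adjoint on $\mcH$.

\begin{lem}\label{lem:Q}
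For smooth $f\in\mcH$ and $0<r<R$,
\[
 \langle Qf,f\rangle\ge\|\mcR(J)f\|^2,\qquad
 \|hf\|\le C\bigl(\langle Qf,f\rangle^{1/2}+m\|f\|\bigr).
\]
\end{lem}

\begin{proof}
The first inequality says that $c_m-\mcR(\Omega_0)\ge0$ on $\mcH$. For $n=3$
this operator is $-\mcR(P_1)^2$. For $n\ge5$ we use Kuga's lemma
\cite[Chapter~II, \S2]{BW}: if $\mcL$ is a unitary $G_0$-module and $U$ is a
finite-dimensional one with an admissible scalar product, then the Laplacian of
the relative Lie algebra complex
\[
 \bigl(\mcL^\infty\otimes\textstyle\bigwedge\R^{n-2}\otimes U\bigr)^{K_0}
\]
is the Casimir operator of $U$ minus that of $\mcL$. In particular, this
difference is non-negative.

Take $U=V^0$. By Lemma~\ref{lem:alg}(2), $\Omega_0$ acts on it by $c_m$. By
Lemma~\ref{lem:alg}(3), the $K_0$-module $\mcW$ embeds isometrically into a sum
of copies of $\bigwedge\R^{n-2}\otimes V^0$. Since $c_m-\mcR(\Omega_0)$ acts
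only on the factor $\mcL$, it is non-negative on $\mcH$.

On $K_0$-invariant vectors, $\mcR(K_{ij})$ is the opposite of the action of
$K_{ij}$ on $\mcW$, which has norm at most $m+1$. As $c_m\ge0$, formula
\eqref{eq:Q} gives
\[
 \|\mcR(J)f\|^2+\sum_{j\le n-2}\|\mcR(P_j)f\|^2
 \le\langle Qf,f\rangle+Cm^2\|f\|^2 .
\]
For $r\le1$ the vectors $\xi(x_r)$ in \eqref{eq:h} have bounded length and the
matrices have norm at most $Cm$. The second inequality follows.
\end{proof}

\section{The spectral gap}\label{sec:gap}

We assume from now on that $m$ is large enough for \eqref{eq:MM}.

\begin{lem}\label{lem:tube}
If $u\in\dom D$ has compact support in $\{r<R\}$, then
\[
 \|u\|\le Ck^2m\,\|Du\| .
\]
\end{lem}

\begin{proof}
The tubes are disjoint, so we may consider one of them. The central subgroup
$2\pi\Z/2\pi e\Z$ of $H_e$ acts unitarily on forms on the tube and commutes with
$d$ and $d^*$. It is thus enough to treat separately the forms invariant under
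this finite group and those orthogonal to the invariant ones.

An invariant form $u$ descends to the smooth hyperbolic manifold
$\Lambda\backslash\mcT_1$. By the description of $\dom d$ in
Section~\ref{sec:cone}, pull-back identifies the domain of $d$ there with the
invariant part of its domain on $\Lambda\backslash\mcT_e$. So the descended
form has compact support, and its differential and codifferential, in the sense
of distributions, lie in $L^2$. It is therefore of class $H^1$, and
\eqref{eq:MM} applies.

The eigenvalues of $\mcR(J)$ are of the form $i\alpha$ with
$\alpha\in\frac1e\Z$. On the orthogonal complement of the invariant forms we
have $\alpha\notin\Z$, hence $Q\ge k^{-2}$ by Lemma~\ref{lem:Q}. The operator
$S=hQ^{-1}$ acts there on each level set of $r$, and the same lemma gives
\[
 \|S\|\le Ck^2m .
\]
By ellipticity $Q^{-1}$ preserves smooth forms on $\{0<r<R\}$, and it commutes
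with $d$ because $Q$ does. So \eqref{eq:hom} yields $dS+Sd=1$ on smooth forms.
Approximating in the graph norm of $d$ over compact intervals of $r$, we get the
same identity for $u$, in the sense of distributions on $\{r>0\}$. The form $Su$
has compact support in the tube and $d$ has its maximal domain, so
$Su\in\dom d$. Finally
\[
 \|u\|^2=\langle Su,d^*u\rangle+\langle S\,du,u\rangle
 \le2\|S\|\,\|u\|\,\|Du\| .\qedhere
\]
\end{proof}

\subsection*{Proof of Theorem~\ref{thmC}}
The gap on the tube is of order $1/m$, too small to absorb a cut-off error
directly. We apply \eqref{eq:MM} twice first.

Put $\psi_0=1$. For $j=1,2,3$, let $\psi_j$ be the function of $r$ which is $0$
for $r\le jR/5$, is $1$ for $r\ge(j+1)R/5$, and is affine in between. Then
$|d\psi_j|\le5R^{-1}\psi_{j-1}$.

Let $u\in\dom D$ and $\eta=10/(mR)$; we may assume $\eta\le1$. For $j\ge1$ the
form $\psi_ju$ is supported in the smooth hyperbolic part of $M'$, so
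\eqref{eq:MM} gives
\[
 \|\psi_ju\|\le\frac2m\|Du\|+\eta\|\psi_{j-1}u\| .
\]
Hence $\|\psi_2u\|\le\frac4m\|Du\|+\eta^2\|u\|$. We apply
Lemma~\ref{lem:tube} to $(1-\psi_3)u$ and use $\psi_3\le\psi_2$:
\[
 \|u\|\le Ck^2m\bigl(\|Du\|+R^{-1}\|\psi_2u\|\bigr)
 \le C'k^2m\|Du\|+\frac{C'k^2}{mR^3}\|u\| ,
\]
where $C'$ depends only on $n$. If $m\ge2C'k^2R^{-3}$, the last term can be
absorbed, and $\|u\|\le2C'k^2m\|Du\|$. This is the spectral bound, and the
cohomology vanishes by \eqref{eq:prim}.\qed

\section{Heat kernel estimates}\label{sec:heat}

In the rest of the paper $M$, $B$ and $k$ are fixed, $m$ is large, and
\[
 \eps=m^{-1/4}.
\]
The positive constants $c$ and $C$ may depend on $M$, $B$, $k$, but not on
$m$, $p$, $F$. We may assume $B\ne\emptyset$; otherwise all terms involving $B$
are simply omitted below.

\subsection{A family of smooth metrics}
Fix a smooth non-decreasing function $\beta$, equal to $0$ on $[0,1]$ and to $1$
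on $[2,\infty[$. Fix also a smooth function $s_0$ on $[0,R]$ such that
$s_0(r)=r^2$ near $0$, $s_0'(r)>0$ for $r>0$, and $s_0(r)=r$ for $r\ge R/2$. Put
\[
 s(r)=\beta(r/\eps)\,s_0(r),\qquad
 b_e(r)=\frac{1+(e-1)\beta(8r/\eps)}{e}\,\sinh r .
\]
On each tube of $M'$ we replace the cone metric by
\[
 g_\eps=dr^2+b_e(r)^2d\theta^2+\cosh^2\!s(r)\;g_{\Hyp^{n-2}} .
\]
This defines a smooth metric on $M'$. Let $\varphi\colon M'\to M$ be the
composition of $p$ with the map $(r,\theta,y)\mapsto(s(r),\theta,y)$ of the
tubes, extended by the identity. It is smooth and homotopic to $p$. We identify
the flat bundle $p^*E_m$ with $\varphi^*E_m$ and use the metric of the latter.
Let $\Delta_\eps$ be the resulting Laplacian on forms of all degrees with values
in $p^*E_m\otimes F$.

The construction applies in particular to $M$ itself, with $p=\mathrm{id}$. It
has the following properties.
\begin{itemize}
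\item[(a)] On $\{r\ge\eps/4\}$, both metrics on $M'$ are lifted from the
 corresponding ones on $M$.
\item[(b)] On $\{r\le\eps\}$, the manifold is locally the Riemannian product of
 $\Hyp^{n-2}$ and a disc. The flat Hermitian bundle $\varphi^*E_m$ is pulled
 back from the first factor.
\item[(c)] $|d\varphi|+|\nabla d\varphi|\le C$. Indeed, on $\{r\le\eps\}$ the
 map is locally a projection. Elsewhere in the tube its normal component is
 $z\mapsto s(|z|)z/|z|$ in local Cartesian coordinates, and
 $|s''|+s'/r+s/r^2\le C$.
\item[(d)] The rescaled metrics $\eps^{-2}g_\eps$ have uniformly bounded
 geometry. In particular $|\mathrm{Riem}|\le C\sqrt m$.
\item[(e)] On $\{r\ge2\eps\}$ all singular values of $d\varphi$ are at least
 $c\eps$. Throughout the tubes, $d\varphi$ is isometric in the directions of
 $\Hyp^{n-2}$.
\end{itemize}

\subsection{Large times}

\begin{lem}\label{lem:low}
We have $\Delta_\eps\ge m^{-C}$.
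\end{lem}

\begin{proof}
Let $\Phi\colon M'\to M'$ replace $r$ by $(1-1/m)s(r)+r/m$ on the tubes. It is a
homeomorphism, and a diffeomorphism off $p^{-1}(B)$. From $g_\eps$ to the cone
metric it is bi-Lipschitz with constant $Cm$.

The points $p\Phi(x)$ and $\varphi(x)$ are joined by a radial segment of length
at most $1/m$. Flat parallel transport along this segment changes the norm of
$E_m$ by a factor at most $\exp(1)$. So pull-back by $\Phi$ gives an isomorphism
between the two Hilbert complexes whose norm, and that of its inverse, are at
most $m^C$. The claim follows from Theorem~\ref{thmC} and \eqref{eq:prim}.
\end{proof}

The next lemma bounds the number of eigenvalues below $m$.

\begin{lem}\label{lem:tail}
We have
\begin{align}
 \Tr\exp(-\Delta_\eps/m)&\le C\,\rk F\,\deg p\;\sqrt m\,\dim V,\label{eq:count}\\
 \int_{1/m}^\infty\Tr\exp(-t\Delta_\eps)\,\frac{dt}t
   &\le C\,\rk F\,\deg p\;\sqrt m\,\log m\,\dim V .\label{eq:tail}
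\end{align}
\end{lem}

\begin{proof}
By Lemma~\ref{lem:weitz}, (c) and (d), we have
$\Delta_\eps\ge\nabla^*\nabla+W-Cm$. The Golden--Thompson inequality
\cite[Chapter~8]{Si} gives
\[
 \Tr\exp(-\Delta_\eps/m)
 \le C\Tr\bigl(\exp(-\nabla^*\nabla/m)\exp(-W/m)\bigr).
\]
By Kato's inequality~\cite{HSU}, the norm of the heat kernel of $\nabla^*\nabla$
is bounded by the scalar heat kernel. At time $1/m\le\eps^2$ the latter is at
most $Cm^{n/2}$, by (d). Therefore
\[
 \Tr\exp(-\Delta_\eps/m)
 \le C\,\rk F\;m^{n/2}\int_{M'}\tr_V\exp(-W/m)\,d\vol .
\]

On $\{r\ge2\eps\}$ we compute $W$ in a frame of singular vectors of $d\varphi$.
By (e) and Lemma~\ref{lem:alg}(1) we get $W\ge c\eps^2m^2$. So the integrand is
at most $\exp(-c\sqrt m)\dim V$ there.

The set $\{r\le2\eps\}$ has volume at most $C\eps^2\deg p$. On it, by (e), $W$
dominates a unitary conjugate of $W_0$. By Lemma~\ref{lem:alg}(4) this set
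contributes at most
\[
 C\,\rk F\;m^{n/2}\,\eps^2\deg p\;m^{-(n-2)/2}\dim V .
\]
This proves \eqref{eq:count}. For $t\ge1/m$, Lemma~\ref{lem:low} gives
\[
 \Tr\exp(-t\Delta_\eps)\le\exp\bigl(-m^{-C}(t-1/m)\bigr)\Tr\exp(-\Delta_\eps/m),
\]
and \eqref{eq:tail} follows by integration.
\end{proof}

Let $w(t)$ be the pointwise trace of the heat kernel on forms of all degrees on
$\Hyp^{n-2}$ with values in $V$. It does not depend on the point.

\begin{lem}\label{lem:tailB}
We have $\int_{1/m}^\infty w(t)\,dt/t\le C\log m\,\dim V$.
\end{lem}

\begin{proof}
Apply the proof of \eqref{eq:count} to the inclusion of the closed manifold $B$
into $M$, for which $W$ is conjugate to $W_0$. The heat trace of $B$ at time
$1/m$ is then at most $C\dim V$. By the locality estimate \eqref{eq:local}
below, which does not use the present lemma, $w(1/m)\le C\dim V$. As $w$ is
decreasing, the same bound holds for all $t\ge1/m$.

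We claim also that $w(t)\le m^Ct^{-1/2}$ for $t\ge1$. For $n=3$ this is clear.
For $n\ge5$ we use the Plancherel theorem for $G_0$, in the form recalled in
\cite[Section~5]{BV} and \cite{MP}. Since $n-2$ is odd, only the principal series
occurs. It is indexed by an irreducible representation $\sigma$ of $\SO(n-3)$
and by $\nu\in\R$. Its Plancherel density is a polynomial in $\nu$ and in the
highest weight of $\sigma$, and its Casimir eigenvalue is a constant depending
on $\sigma$, minus $\nu^2$.

By Kuga's lemma the Laplacian acts, for each irreducible summand of $V$ and each
$\sigma$, by $a+\nu^2$ with $a$ independent of $\nu$. We have $a\ge0$ because the
Laplacian is non-negative. The $\sigma$ which occur have highest weights of size
$O(m)$, and their multiplicities are at most $2^n\dim V\le m^C$. So
\[
 w(t)\le m^C\int_\R(1+|\nu|)^C\exp(-t\nu^2)\,d\nu ,
\]
which proves the claim. The two bounds on $w$ give the lemma.
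\end{proof}

\subsection{Small times}
We use finite propagation speed as in Cheeger--Gromov--Taylor~\cite{CGT}.
Consider two of the complete manifolds with flat Hermitian bundles which occur
in this section. Suppose that they are isomorphic over the balls of radius
$\eps/8$ around points $x_1$ and $x_2$. Then their heat kernels satisfy, in
operator norm,
\begin{equation}\label{eq:local}
 \bigl|\mathcal K^1_t(x_1,x_1)-\mathcal K^2_t(x_2,x_2)\bigr|
 \le m^C\exp(-c\,\eps^2/t),\qquad0<t\le1/m .
\end{equation}

To check the dependence on $m$, write $\exp(-tD^2)$ as a Gaussian average of the
wave operators $\exp(isD)$. For $|s|\le\eps/16$ the two wave operators agree on
forms supported in the ball of radius $\eps/16$. So the difference of the two
operators $D^a\exp(-tD^2)D^b$, compressed to that ball, has norm at most
$C_{a,b}\,\eps^{-a-b}\exp(-c\eps^2/t)$. After lengths are multiplied by $m$, the
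coefficients of $D$ in a radial unitary gauge are bounded with all their
derivatives on unit balls. The elliptic and Sobolev inequalities therefore cost
only a fixed power of $m$. The constants do not depend on $F$, which is locally
trivial.

For a closed manifold with a flat Hermitian bundle, put
\[
 \Theta(t)=\frac12\sum_j(-1)^jj\,\Tr\exp(-t\Delta_j),
\]
where $\Delta_j$ acts on $j$-forms. Write $\Theta_{M'}$ for this function with
coefficients $p^*E_m\otimes F$, and $\Theta_M$ for the one with coefficients
$E_m$, both for the metrics constructed above. On $\Hyp^d$, $d\in\{n-2,n\}$, we
define $\Theta_d(t)$ by the same formula, with coefficients $V$ and with the
pointwise trace.

\begin{lem}\label{lem:small}
For $0<t\le1/m$,
\begin{multline*}
 \Bigl|\frac{\Theta_{M'}(t)}{\rk F}-\deg p\cdot\Theta_M(t)
 +\sum_{B'}\bigl(e(B')-1\bigr)\vol(B')\,\Theta_{n-2}(t)\Bigr|\\
 \le\deg p\cdot m^C\exp(-c\,\eps^2/t).
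\end{multline*}
\end{lem}

\begin{proof}
Call a quantity \emph{negligible} if it is bounded by $m^C\exp(-c\eps^2/t)$ for
some $c$ and $C$. This class is stable under multiplication by powers of $m$ and
of $1/t$. By Lemma~\ref{lem:weitz} and Kato's inequality,
$|\Theta_{n-2}(t)|\le m^Ct^{-n/2}$ for $t\le1/m$. So the class is also stable
under multiplication by $\Theta_{n-2}(t)$.

For large $m$, the bundle $F$ is trivial on all balls of radius $\eps/8$. If the
centre of such a ball lies in $\{r\ge\eps/2\}$, then $p$ maps it isometrically
onto a ball of $M$, by (a). By \eqref{eq:local}, the contributions of
$\{r\ge\eps/2\}$ to $\Theta_{M'}/\rk F$ and to $\deg p\cdot\Theta_M$ therefore
differ by $\deg p$ times a negligible term.

For the remaining region we introduce comparison surfaces. Let $\Sigma_1$ be a
fixed sphere of revolution, symmetric about its equator, which is hyperbolic
near its poles. Let $\Sigma_e$ be its $e$-fold covering branched at the poles,
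with the metric $dr^2+b_e(r)^2d\theta^2$ near them. Let $I_e(t)$ be the integral,
over one polar disc $\{r\le\eps/2\}$, of the pointwise supertrace of the heat
kernel on forms of $\Sigma_e$.

By the McKean--Singer formula the total supertrace is $\chi(\Sigma_e)=2$.
Outside the two discs, \eqref{eq:local} compares $\Sigma_e$ with $\Sigma_1$.
Hence $2-2I_e(t)$ and $e(2-2I_1(t))$ differ by a negligible term, that is,
\begin{equation}\label{eq:euler}
 I_e(t)-eI_1(t)=1-e+\text{negligible}.
\end{equation}

By (b), on $\{r\le\eps/2\}$ we may compare $M'$ with
$\Hyp^{n-2}\times\Sigma_e$. The heat kernel of this product is a tensor product,
and the degree of a form is the sum of two degrees. The pointwise supertrace of
the heat kernel of $\Hyp^{n-2}$ is zero. Indeed, by Kuga's lemma the Laplacian is
given by Casimir operators, and the even and odd parts of $\bigwedge\R^{n-2}$
are isomorphic $K_0$-modules. So the integrand of $\Theta$ on the product is
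$\Theta_{n-2}(t)$ times the pointwise supertrace on $\Sigma_e$.

Up to $\deg p$ times negligible terms, the region $\{r\le\eps/2\}$ thus
contributes
\[
 \sum_{B'}\vol(B')\,I_{e(B')}(t)\,\Theta_{n-2}(t)
 \quad\text{and}\quad
 \deg p\cdot\vol(B)\,I_1(t)\,\Theta_{n-2}(t)
\]
to $\Theta_{M'}/\rk F$ and to $\deg p\cdot\Theta_M$ respectively. Since
$\deg p\cdot\vol(B)=\sum_{B'}e(B')\vol(B')$, the lemma follows from
\eqref{eq:euler}.
\end{proof}

\section{The analytic torsion}\label{sec:torsion}

In odd dimensions the expansion of $\Theta(t)$ at $t=0$ has no constant term. So
$\int_0^{t_0}t^{z-1}\Theta(t)\,dt$ continues holomorphically to $z=0$. We denote
its value there by $\fp\int_0^{t_0}\Theta\,dt/t$. The analytic torsion of an
acyclic flat bundle is given, for any $t_0>0$, by
\begin{equation}\label{eq:T}
 \log T=\fp\int_0^{t_0}\Theta(t)\,\frac{dt}t
        +\int_{t_0}^\infty\Theta(t)\,\frac{dt}t .
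\end{equation}
It depends neither on the Riemannian nor on the Hermitian metric~\cite{Mu1}. The
number $\tau_d(V)$ is defined by the same expression, with $\Theta_d$ in place of
$\Theta$.

We use two known facts. The first concerns signs: for $d$ odd and every
finite-dimensional representation $U$ of $\SO_0(d,1)$ with an admissible scalar
product,
\begin{equation}\label{eq:sign}
 (-1)^{(d-1)/2}\,\tau_d(U)\ge0 .
\end{equation}
For $d\ge3$ this is \cite[Proposition~5.2]{BV}. For $d=1$, a weight $\kappa$
contributes $-\frac12(4\pi t)^{-1/2}\exp(-t\kappa^2)$ to $\Theta_1$, hence
$|\kappa|/2$ to $\tau_1$. The second is the theorem of M\"uller and
Pfaff~\cite{MP}: for large $m$,
\begin{equation}\label{eq:MP}
 \begin{gathered}
 \log T(M;E_m)=\vol(M)\,\tau_n(V_m)+O(\exp(-cm)),\\
 c\,m\dim V_m\le|\tau_n(V_m)|\le C\,m\dim V_m .
 \end{gathered}
\end{equation}

\subsection*{Proof of Theorem~\ref{thmD}}
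By Theorem~\ref{thmC}, the bundles $p^*E_m\otimes F$ and $E_m$ are acyclic for
large $m$. So we may compute their torsions with the metrics of
Section~\ref{sec:heat}. Express the three terms of
\begin{multline*}
 \frac{\log T(M';p^*E_m\otimes F)}{\rk F}-\deg p\cdot\log T(M;E_m)\\
 +\sum_{B'}\bigl(e(B')-1\bigr)\vol(B')\,\tau_{n-2}(V_m)
\end{multline*}
by \eqref{eq:T}, with $t_0=1/m$.

By Lemma~\ref{lem:small} the three finite parts add up to a convergent integral.
Since $\eps^2m=\sqrt m$, it is at most $\deg p\cdot m^C\exp(-c\sqrt m)$ in
absolute value.

The three integrals over $[1/m,\infty[$ are bounded by Lemma~\ref{lem:tail},
applied to $M'$ and to $M$, and by Lemma~\ref{lem:tailB}. Together they are
\[
 O\bigl(\deg p\cdot\sqrt m\,\log m\cdot\dim V_m\bigr).
\]
It remains to insert the first line of \eqref{eq:MP} and to note that
$\vol(M')=\deg p\cdot\vol(M)$ for the cone metric.\qed

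\section{Integral homology of the coverings}\label{sec:hom}

Let now $M$ be standard arithmetic, with form $q$ over $\K$. The local systems
are constructed as in \cite[Section~8]{BV} and \cite{MP2}.

All weights of $\operatorname{Sym}^m\bigl(\bigwedge^{l+1}\K^{n+1}\bigr)$ have
coordinates in $[-m,m]$. Hence the largest eigenvalue of the Casimir element on
this space is $(l+1)m(m+l)$, and it is attained exactly at the highest weights
$(m,\dots,m,\pm m)$. The corresponding eigenspace $Z_m$ is a representation of
$\SO(q)$ over $\K$. Its complexification is the sum $V_m^+\oplus V_m^-$ of our
two representations.

The tensor product $\bigotimes_\sigma Z_m^\sigma$, taken over all real
embeddings $\sigma$ of $\K$, is a representation of
$\operatorname{Res}_{\K/\Q}\SO(q)$ defined over $\Q$. So the arithmetic group
$\Gamma$ preserves a lattice in it. This lattice defines $L_m$. At all
embeddings but one the form $q$ is definite and $\Gamma$ acts through a compact
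group. Therefore
\begin{equation}\label{eq:L}
 L_m\otimes\C=(E_m^+\oplus E_m^-)\otimes F_m ,
\end{equation}
where $F_m$ is a unitary flat bundle on $M$.

\subsection*{Proof of Theorem~\ref{thmB}}
Let $m$ be large. By \eqref{eq:L} and Theorem~\ref{thmC}, the bundle
$p^*L_m\otimes\C$ is acyclic. So the cohomology groups of $p^*L_m$ are finite,
and by Poincar\'e duality so are its homology groups.

This bundle is unimodular, since its holonomy preserves a lattice. M\"uller's
extension~\cite{Mu1} of the Cheeger--M\"uller theorem says that its analytic
torsion equals its Reidemeister torsion. For a rationally acyclic integral local
system the latter is the alternating product of the orders of the cohomology
groups; see \cite{Ch} and \cite[Section~2]{BV}. With the convention
\eqref{eq:T}, and by Poincar\'e duality,
\begin{align*}
 \log T(M';p^*L_m\otimes\C)
 &=\sum_j(-1)^{j+1}\log|H^j(M';p^*L_m)|\\
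 &=\sum_j(-1)^j\log|H_j(M';p^*L_m)| .
\end{align*}

We apply Theorem~\ref{thmD} to $V_m^+$ and to $V_m^-$, with $F=p^*F_m$. The
dependence of $F$ on $m$ does no harm, since the theorem is uniform in $F$. By
\eqref{eq:sign} and \eqref{eq:MP},
\[
 (-1)^l\tau_n(V_m^\pm)\ge c\,m\dim V_m^\pm,\qquad
 -(-1)^l\tau_{n-2}(V_m^\pm)\ge0 .
\]
Consequently
\[
 \sum_j(-1)^{j+l}\log|H_j(M';p^*L_m)|
 \ge\rk(L_m)\,\deg p\,\bigl(c\,m-C\sqrt m\,\log m\bigr).
\]
The constants depend only on $M$, $B$ and $k$. For large $m$ the last factor is
at least $cm/2$, which proves the theorem.\qed

\end{document}
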